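\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\def\co{\colon\thinspace}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\rmd}{\mathrm d}
\newcommand{\rme}{\mathrm e}
\newcommand{\Act}{\mathcal A}
\newcommand{\RR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\wS}{\widetilde S}
\newcommand{\wP}{\widetilde P}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\PD}{PD}

\begin{document}

\title[The strong Weinstein conjecture in dimension three]
{Inflation, Birkhoff sections, and the strong Weinstein conjecture in dimension three}
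\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the strong Weinstein conjecture for all closed contact $3$-manifolds. In fact, every periodic Reeb orbit is a component of a null-homologous Reeb link. On the way we show that every Reeb flow on a closed $3$-manifold has a Birkhoff section.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction\label{sec:intro}}

Let $\alpha$ be a contact form on a closed manifold $M$, with contact structure $\xi=\ker\alpha$ and Reeb vector field $R$. The Weinstein conjecture \cite{wein79} predicts a periodic orbit of $R$. In dimension $3$ it is a theorem of Taubes \cite{taub07}. A {\bf Reeb link} is a finite sum of simple periodic orbits, oriented by $R$, with positive integer multiplicities. The {\bf strong Weinstein conjecture} of Abbas--Cieliebak--Hofer \cite{ach05} asks for a non-empty Reeb link that is {\bf null-homologous}, i.e.\ whose class in $H_1(M;\Z)$ vanishes.

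This conjecture was verified in \cite{ach05} for planar contact structures. Extending work of Geiges--Zehmisch \cite{gz12}, Suhr--Zehmisch \cite[Theorem 1.1]{sz17} proved it for the concave boundary of a symplectic cobordism that carries an essential local foliation by holomorphic spheres. Cobordisms with overtwisted positive end are treated in \cite{ssz}. In dimension $3$ Taubes finds a non-empty Reeb link in each class $\Gamma$ for which $c_1(\xi)+2\PD(\Gamma)$ is torsion, and this settles the case that $c_1(\xi)$ is torsion. The general $3$-dimensional case is listed as open in Hutchings' recent survey \cite[Section 1.2]{hut26}. We show that in dimension $3$ no hypothesis is needed, and that one component of the link can be prescribed.

\begin{thm}
\label{thm:main}
Let $\alpha$ be a contact form on a closed $3$-manifold. Then every simple periodic Reeb orbit is a component of a null-homologous Reeb link. In particular, the strong Weinstein conjecture holds in dimension $3$.
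\end{thm}

\begin{rem}
The theorem removes the cobordism and the spheres from the existence statement of \cite{sz17} when $\dim M=3$. It does not bound the action of the link, cf.\ Section \ref{subsec:limits}. We prove nothing in dimensions $\geq5$, where the conjecture remains open.
\end{rem}

A {\bf Birkhoff section} is a compact immersed surface that is bounded by periodic orbits, has embedded interior transverse to $R$, and meets every orbit in forward and in backward time. Building on the broken books of Colin--Dehornoy--Rechtman \cite{cdr23}, Birkhoff sections were constructed by Contreras--Mazzucchelli \cite{cm22} for Kupka--Smale Reeb flows, and by Colin--Dehornoy--Hryniewicz--Rechtman \cite{cdhr} for an open and dense set of contact forms. Our first step is to dispense with genericity.

\begin{thm}
\label{thm:birkhoff}
Every Reeb flow on a closed connected $3$-manifold has a Birkhoff section. More precisely, the blow-up of $M$ along a suitable finite set of periodic orbits fibres over the circle with connected fibres that are transverse to the flow, also along the boundary.
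\end{thm}

The following dichotomy was known for non-degenerate forms \cite{cdr23} and when $c_1(\xi)$ is torsion \cite{chhl2}, see \cite[Section 1.5]{hut26}. We reduce the general case to the latter.

\begin{cor}
\label{cor:twoinf}
Every Reeb flow on a closed connected $3$-manifold has either two or infinitely many simple periodic orbits.
\end{cor}

The proofs rest on the Weyl law for embedded contact homology (ECH) \cite{chr15}. By the theory of Schwartzman and Fried \cite{schw57,frie82}, the obstruction to Theorem \ref{thm:birkhoff} is an invariant measure that links with no collection of periodic orbits. That linking is the issue was recognised in \cite{cdhr}. We inflate the contact form along such a measure. This gains volume at almost no cost in action, contrary to the Weyl law. The idea of inflating a contact form without changing its dynamics is due to Hutchings \cite{hut25}, who inflates along a surface. The estimates that we need for measures are akin to those for asymptotic linking numbers \cite{arn86,ghys09}.

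If Theorem \ref{thm:main} fails, some cohomology class is non-negative on all periodic orbits and positive on one. A variant of Irie's closing argument \cite{irie15} yields, near almost any point, returning orbit segments on which this class is at most slightly positive. We show that neither a horseshoe nor a twisting annulus on which the class is positive can accommodate such segments. This part is modelled on the work of Addas-Zanata \cite{az15} and Le Calvez--Tal \cite{lt18} on a conjecture of Boyland. It borrows the use of Nielsen--Thurston theory from \cite{lec22} and that of annular covers from \cite{glp}.

Section \ref{sec:def} collects definitions and the input from ECH, and Section \ref{sec:ex} discusses examples. Theorem \ref{thm:birkhoff} is proved in Section \ref{sec:infl}. Sections \ref{sec:return} and \ref{sec:nt} study the return map. Section \ref{sec:proof} contains the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:twoinf}.

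%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Definitions\label{sec:def}}

From now on $M$ is a closed connected $3$-manifold. We write $\phi_t$ for the Reeb flow, $\Omega=\alpha\wedge\rmd\alpha$, and $V=\int_M\Omega$. The {\bf action} of a Reeb link $\Lambda$ is $\Act(\Lambda)=\int_\Lambda\alpha$. We allow $\Lambda$ to be empty. We will use the following consequence of the Arzel\`a--Ascoli theorem. If vector fields $R_j$ converge uniformly to a Reeb vector field, then any sequence of finite collections of periodic orbits of $R_j$ with bounded total period has a subsequence that converges to a Reeb link.

\subsection{Blow-up\label{subsec:blowup}}

Let $L$ be a finite union of simple periodic orbits. The {\bf blow-up} $N_L$ is obtained by replacing each of them with its torus of normal directions. The field $R$ lifts to a smooth vector field tangent to $\partial N_L$. On a boundary torus the flow is the suspension of a circle diffeomorphism, so all invariant probability measures there have the same asymptotic cycle. Hence, for an invariant measure $\mu$ on $M$ and a closed $1$-form $w$ on $N_L$, the number
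\[
\langle w,\mu\rangle=\int_{N_L}w(R)\,\rmd\tilde\mu
\]
does not depend on the invariant lift $\tilde\mu$ of $\mu$. It depends only on the class of $w$, is weakly continuous in $\mu$, and does not change when $L$ is enlarged. We regard a simple periodic orbit $\gamma$ as the measure $\rmd t$ of mass $\Act(\gamma)$.

\begin{defn}
An invariant probability measure $\mu$ is {\bf unlinked} if $\langle w,\mu\rangle=0$ for all $L$, including $L=\emptyset$, and all $w\in H^1(N_L;\R)$.
\end{defn}

\begin{lem}
\label{lem:schwartz}
If there is no unlinked measure, then Theorem \ref{thm:birkhoff} holds.
\end{lem}

\begin{proof}
The invariant probability measures annihilated by $H^1(N_L;\R)$ form a compact set that decreases as $L$ grows. So this set is empty for some $L$. The asymptotic cycles of invariant probability measures on $N_L$ then form a compact convex set that misses $0$, and a primitive integral class is positive on it. Averaging a representative over a long time gives a closed form $y$ with $y(R)>0$ on $N_L$. Integration of $y$ defines the fibration. For the passage to a Birkhoff section in $M$ see the Schwartzman--Fried--Sullivan criterion in \cite{cdhr}.
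\end{proof}

\subsection{Spectral invariants\label{subsec:spec}}

Fix $\Gamma\in H_1(M;\Z)$ with $c_1(\xi)+2\PD(\Gamma)$ torsion. There are non-zero homogeneous classes $\sigma_0,\sigma_1,\ldots$ in $\mathrm{ECH}(M,\xi,\Gamma)$ with $U\sigma_{k+1}=\sigma_k$, see \cite{ch16}. Their spectral invariants $c_k$ have the following properties, for every contact form $\alpha$ that defines the co-oriented structure $\xi$.
\begin{itemize}
\item[(S1)] $c_k(\alpha)$ is the action of a Reeb link in the class $\Gamma$, see \cite{ch16}.
\item[(S2)] $(\min h)\,c_k(\alpha)\leq c_k(h\alpha)\leq(\max h)\,c_k(\alpha)$ for positive functions $h$, see \cite{hut11,ch16}.
\item[(S3)] $c_k(\alpha)^2/k\to2\int_M\alpha\wedge\rmd\alpha$, see \cite[Theorem 1.3]{chr15}.
\item[(S4)] If a finite disjoint union $(X,\omega)$ of closed symplectic $4$-balls embeds into the negative half-symplectisation $\big((-\infty,0)\times M,\rmd(\rme^a\alpha)\big)$, then $c_k(\alpha)\geq c_k(X)$, see \cite[Section 3]{chr15}. The ECH capacities $c_k(X)$ satisfy $c_k(X)^2/k\to2\int_X\omega^2$, see \cite{hut11}.
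\end{itemize}
Along any path of contact forms starting at $\alpha$ we define $c_k$ by Gray stability.

\begin{lem}
\label{lem:deriv}
Let $\alpha_s$, $s\in[0,s_0]$, be a smooth path of contact forms with $\alpha_0=\alpha$. Let $b\geq0$ and $E>c_k(\alpha)+bs_0$. Suppose that $\int_\Lambda\dot\alpha_s\leq b$ for all $s$ and all Reeb links $\Lambda$ of $\alpha_s$ in the class $\Gamma$ of action at most $E$. Then $c_k(\alpha_{s_0})\leq c_k(\alpha)+bs_0$.
\end{lem}

\begin{proof}
A Lie derivative of $\alpha_s$ integrates to zero over its periodic orbits, so by Gray stability we may assume that $\ker\alpha_s=\xi$. By compactness the hypothesis survives a $C^\infty$-small perturbation of the path if $b$ is increased slightly. By (S2) and \cite[Lemma 3.2]{irie21} we may therefore assume that $\alpha_s$ is non-degenerate for almost all $s$. The function $s\mapsto c_k(\alpha_s)$ is Lipschitz by (S2). Consider a non-degenerate parameter at which it is differentiable and smaller than $E$. The finitely many links of action at most $E$ continue smoothly, and by (S1) the function agrees at each nearby parameter with the action of one of them. So its derivative is one of the numbers $\int_\Lambda\dot\alpha_s\leq b$, cf.\ \cite[Lemma 3.4]{irie21}. Now integrate. The resulting bound keeps $c_k(\alpha_s)$ below $E$.
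\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Examples and Applications\label{sec:ex}}

\subsection{Hypersurfaces and surface bundles}

Theorem \ref{thm:main} applies to every closed hypersurface of contact type in every symplectic $4$-manifold, and to both ends of every $4$-dimensional symplectic cobordism.

For an example with non-torsion Chern class, let $M$ fibre over the circle with fibre of genus $g\geq2$, and let $\xi$ be homotopic as a plane field to the tangent bundle of the fibres. The links found by Taubes have intersection number $\pm(g-1)$ with the fibre. By Theorem \ref{thm:main} there are periodic orbits with intersection numbers of both signs.

\subsection{Limits of the statement\label{subsec:limits}}

By Theorem \ref{thm:main} the classes of Reeb links form a subgroup of $H_1(M;\Z)$. For $\cos z\,\rmd x+\sin z\,\rmd y$ on the $3$-torus this subgroup has infinite index, and no single periodic orbit is null-homologous. The action bound of \cite{sz17} cannot be replaced by a bound in terms of $V$, since every $\xi$ has contact forms of volume $1$ all of whose periodic orbits are arbitrarily long \cite{abhs19}.

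%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Inflation along an invariant measure\label{sec:infl}}

Arguing by contradiction, we assume in this section that $\mu$ is unlinked. Fix a Riemannian metric on $M$. The letter $C$ denotes constants that depend only on $(M,\alpha)$ and on auxiliary choices made once for $(M,\alpha)$. Constants $C'$ may also depend on $\mu$ and $\delta$, but not on $\eps$.

\subsection{Regularisation}

\begin{prop}
\label{prop:reg}
For each $\delta>0$ there are a smooth function $\zeta$ and an integrable function $I\co M\to[0,\infty]$ with the following property. For all small $\eps>0$ there are a smooth $1$-form $\beta_\eps$, a function $\rho_\eps\geq0$ and a vector field $Z_\eps$ such that
\[
\rmd\beta_\eps=i_{X_\eps}\Omega\;,\qquad X_\eps=\rho_\eps R+Z_\eps\;,
\]
and
\begin{itemize}
\item[(a)] $|Z_\eps|\leq C'\eps\rho_\eps$ and $|\beta_\eps|\leq I$;
\item[(b)] $|\beta_\eps(R)-\zeta|\leq C\delta$ and $|\beta_\eps(Z_\eps)|\leq C\delta\rho_\eps$;
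\item[(c)] $\int_M\zeta\,\Omega\geq1-C\delta$;
\item[(d)] $\big|\int_\Lambda\zeta\,\rmd t-\int_{\Lambda'}\zeta\,\rmd t\big|\leq C\delta\big(\Act(\Lambda)+\Act(\Lambda')\big)$ for any two homologous Reeb links $\Lambda,\Lambda'$.
\end{itemize}
\end{prop}

\begin{proof}
Periods are bounded from below, so only finitely many simple periodic orbits $\gamma_i$, $i\geq1$, satisfy $a_i:=\mu(\gamma_i)/\Act(\gamma_i)\geq\delta$. Call them {\it heavy} and write $\mu=\nu+\sum a_i\gamma_i$.

{\it Step 1: The measure $\nu$.}
Choose a parallelisation $e_1,e_2,e_3$ of $M$. For $v\in\R^3$ let $\Psi_v$ be the time-one map of $e_v=\sum v_je_j$. After scaling the frame, $v\mapsto\Psi_v(z)$ embeds the closed unit ball for each $z\in M$. Let $\psi$ be a smooth probability density supported in the open unit ball. For $0<r\leq1$ write its image under $v\mapsto\Psi_{rv}(z)$ as $K_r(\cdot,z)\,\Omega$. Then $0\leq K_r\leq Cr^{-3}$, and $K_r(x,z)=0$ unless $\dist(x,z)\leq Cr$. On the support of $K_r$ define $v$ by $x=\Psi_{rv}(z)$ and put $R'=T\Psi_{rv}(R(z))\in T_xM$, so that $|R'-R(x)|\leq Cr$. Set
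\[
\rho^0_r=\int K_r\,\rmd\nu(z)\;,\quad
X^0_r=\int K_r\,R'\,\rmd\nu(z)\;,\quad
b_r=\int K_r\,\Omega(e_v,R',\cdot\,)\,\rmd\nu(z)\;.
\]
Then $X^0_r=\rho_r^0R+Z^0_r$ with $|Z^0_r|\leq Cr\rho^0_r$. For every $1$-form $w$ we have
\[
\int_Mw(X^0_r)\,\Omega=\iint\psi(v)\,(\Psi_{rv}^*w)(R)\,\rmd\nu\,\rmd v\;.
\]
Thus $i_{X^0_r}\Omega$ is closed and represents the asymptotic cycle of $\nu$. By Cartan's formula and the invariance of $\nu$, the $r$-derivative of this integral is $\int b_r\wedge\rmd w=\int w\wedge\rmd b_r$. So the form $\beta^0_r=-\int_r^1b_{r'}\,\rmd r'$ satisfies $\rmd\beta_r^0=i_{X^0_r-X^0_1}\Omega$. It is dominated by $\int_0^1|b_r|\,\rmd r$, which is integrable because $\|b_r\|_{L^1}\leq C$.

In a flow box of uniform size centred at $x$ write $\nu=\tau_x\otimes\rmd t$. Let $|z|$ be the distance from the centre in the transverse disc and $\tau(x,r)=\tau_x\{|z|\leq r\}$. An atom of $\tau_x$ belongs to a periodic orbit that is not heavy, so its mass is smaller than $\delta$. By compactness we can choose $r_1$ with $\tau(x,Cr_1)\leq2\delta$ for all $x$, for the constants $C$ below. We have $\Omega(e_v,R',R)=\Omega(e_v,R'-R,R)$. The component of $re_v$ orthogonal to $R(x)$ has length at most $C(|z|+r^2)$. Hence, for $r\leq r_1$,
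\[
|b_r(x)|\leq Cr^{-2}\tau(x,Cr)\;,\qquad
|b_r(R)(x)|\leq Cr^{-2}\int_{|z|\leq Cr}\big(|z|+r^2\big)\,\rmd\tau_x\;.
\]
Integrating in $r$, in the second case with Fubini's theorem, we obtain for $r\leq r'\leq r_1$
\begin{equation}
\label{eq:light}
r|\beta^0_r(x)|\leq C\tau(x,Cr')+r\,\|\beta^0_{r'}\|_{C^0}\;,\qquad
|\beta^0_r(R)-\beta^0_{r_1}(R)|\leq C\delta\;.
\end{equation}

{\it Step 2: The heavy orbits.}
Choose disjoint tubes about the $\gamma_i$ with positively oriented polar coordinates $(t,\varrho,\theta)$, where $\theta\in\R/\Z$ and $R=\partial_t$ on $\gamma_i$. Let $\omega_i$ be the rotation rate of the flow on the torus $\{\varrho=0\}$ of the blow-up. Average $\rmd\theta-\omega_i\rmd t$ over a long time along this flow and extend the result independently of $\varrho$. This gives a closed form $\vartheta_i$ with meridian period $1$ such that $\vartheta_i(\partial_\theta)>0$ and $\langle\vartheta_i,\gamma_i\rangle=0$. Moreover, $a_i|\vartheta_i(R)|\leq\delta$ on $\{\varrho\leq r_2\}$ for a small $r_2$.

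Let $\chi$ be a non-decreasing function that is $0$ near $0$ and $1$ on $[1,\infty)$, and put $\chi_r=\chi(\varrho/r)$. For $r\leq r_2$ define
\[
i_{X^i_r}\Omega=a_i\,\rmd\chi_r\wedge\vartheta_i\;,\qquad
\beta^i_r=a_i(\chi_r-\chi_{r_2})\,\vartheta_i\;.
\]
These are smooth forms on $M$. The first is closed and represents $a_i[\gamma_i]$, and $\rmd\beta^i_r=i_{X^i_r-X^i_{r_2}}\Omega$. The field $X^i_r$ is supported in $\{\varrho\leq r\}$, where it is a non-negative multiple of the field $\partial_t+c(t,\theta)\partial_\theta$ in $\ker\vartheta_i$. So $X^i_r=\rho^i_rR+Z^i_r$ with $\rho_r^i\geq0$ and $|Z^i_r|\leq C'r\rho^i_r$. Furthermore,
\begin{equation}
\label{eq:heavy}
|\beta^i_r(R)|\leq\delta\;,\qquad
\beta^i_r(X^i_r)=0\;,\qquad
|\beta^i_r|\leq C'\min(1/\varrho,1/r)\;.
\end{equation}

{\it Step 3: The sum.}
Since $\mu$ is null-homologous in $M$, the contraction of $\Omega$ with $X^0_1+\sum X^i_{r_2}$ has a primitive $\beta_*$. For a constant $\kappa\in(0,1)$ set
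\[
\beta_\eps=\beta_*+\beta^0_{\kappa\eps}+\sum\beta^i_\eps\;,\qquad
X_\eps=X^0_{\kappa\eps}+\sum X^i_\eps\;,\qquad
\zeta=\beta_*(R)+\beta^0_{r_1}(R)\;,
\]
and let $\rho_\eps$ and $Z_\eps$ be the corresponding sums. Then (a) and the first half of (b) hold. For the second half we go through the terms, taking $\eps$ small.
\begin{itemize}
\item $|\beta_*(Z_\eps)|\leq C'\eps\rho_\eps$.
\item $|\beta^0_{\kappa\eps}(Z^0_{\kappa\eps})|\leq C\delta\rho^0_{\kappa\eps}$ by \eqref{eq:light}, and $|\beta^i_\eps(Z^i_\eps)|\leq\delta\rho^i_\eps$ by \eqref{eq:heavy}.
\item $|\beta^i_\eps(Z^0_{\kappa\eps})|\leq C'\kappa\rho^0_{\kappa\eps}$ with $C'$ independent of $\kappa$. We fix $\kappa$ with $C'\kappa\leq\delta$.
\item $|\beta^0_{\kappa\eps}(Z^i_\eps)|=o(1)\rho^i_\eps$ as $\eps\to0$. Indeed, $\nu(\gamma_i)=0$, so the term $\tau(x,Cr')$ in \eqref{eq:light} is arbitrarily small for $x$ near $\gamma_i$ and $r'$ small.
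\end{itemize}
Statement (c) follows from (b) and
\[
\int_M\beta_\eps(R)\,\Omega=\int_M\alpha\wedge\rmd\beta_\eps=\int_M\alpha(X_\eps)\,\Omega\longrightarrow\mu(M)=1\;.
\]

{\it Step 4: Proof of (d).}
Let $L$ consist of the heavy orbits and the components of $\Lambda$ and $\Lambda'$. Write $\Lambda-\Lambda'=\sum_{\gamma\subset L}n_\gamma\gamma$. A chain with this boundary is dual to a class $w\in H^1(N_L;\R)$ with meridian periods $\pm n_\gamma$, and by Stokes' theorem
\[
\int_\Lambda\beta_\eps-\int_{\Lambda'}\beta_\eps=\int_{N_L}w\wedge\rmd\beta_\eps=\int w(X^0_{\kappa\eps})\,\Omega+\sum\int w(X^i_\eps)\,\Omega\;.
\]
A $2$-form on $M$ vanishes on the boundary tori, so each summand depends only on the class of $w$. Near $\gamma_i$ we may represent $w$ by a combination of $\vartheta_i$ and $\rmd t$. This shows that the $i$-th summand equals $\langle w,a_i\gamma_i\rangle$.

For the first summand represent $w$ near each $\gamma\subset L$ by $\pm n_\gamma\rmd\theta$ plus a form that is smooth on $M$. Here $\theta$ is the angle of normal exponential coordinates in an orthonormal frame. Then $|w|\leq C|n_\gamma|/\dist(\cdot,\gamma)+O(1)$. The function $w(R)$ is continuous on $N_L$, and on the circle over a point of $\gamma$ its oscillation is at most $C|n_\gamma|$, because $\nabla R$ is bounded. We have $\int w(X^0_r)\,\Omega=\int F_r\,\rmd\nu$ with $F_r(z)=\int K_r(\cdot,z)\,w(R')\,\Omega$. Recall that $|w(R')-w(R)|\leq Cr|w|$, and note that $\int K_r(\cdot,z)\dist(\cdot,\gamma)^{-1}\Omega\leq C/r$ for small $r$. So the functions $F_r$ are uniformly bounded and tend to $w(R)$ off $L$. At $z\in\gamma$ their limit points differ from any value of $w(R)$ over $z$ by at most $C|n_\gamma|$. Therefore
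\[
\limsup_{r\to0}\Big|\int w(X^0_r)\,\Omega-\langle w,\nu\rangle\Big|\leq C\sum|n_\gamma|\,\nu(\gamma)\leq C\delta\big(\Act(\Lambda)+\Act(\Lambda')\big)\;.
\]
Since $\langle w,\mu\rangle=0$, statement (d) follows from (b).
\end{proof}

\subsection{The inflated forms}

Consider $\alpha_{s,\eps}=\alpha+s\beta_\eps$ for $s\geq0$. Its differential is the contraction of $\Omega$ with
\[
R+sX_\eps=(1+s\rho_\eps)\widehat R\;,\qquad
\widehat R=R+\frac{s}{1+s\rho_\eps}\,Z_\eps\;.
\]
By (a) and (b),
\begin{equation}
\label{eq:hatR}
|\widehat R-R|\leq C'\eps\;,\qquad|\beta_\eps(\widehat R)-\zeta|\leq C\delta\;.
\end{equation}
Fix $s_0\in(0,1)$, depending on $\delta$, so small that $\alpha_{s,\eps}(\widehat R)\geq1/2$ for all $s\leq s_0$ and all small $\eps$. Then $\alpha_{s,\eps}$ is a contact form whose Reeb vector field is a positive multiple of $\widehat R$. For small $\eps$ the form $\alpha'=\alpha_{s_0,\eps}$ satisfies
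\[
\alpha'(\widehat R)\geq m:=1+s_0(\zeta-C\delta)\;,
\]
and we may assume $m>0$.

\begin{lem}
\label{lem:upper}
If $\delta$ is small, there is a constant $b_0$ such that for each large $k$ and all sufficiently small $\eps$, depending on $k$,
\[
c_k(\alpha')\leq(1+C\delta s_0)\,c_k(\alpha)+b_0\;.
\]
\end{lem}

\begin{proof}
Fix a Reeb link $\Lambda_0$ of $\alpha$ in the class $\Gamma$, and put $E=2c_k(\alpha)$. A Reeb link $\Lambda$ of $\alpha_{s,\eps}$ in the class $\Gamma$ of action at most $E$ has total $\widehat R$-period at most $2E$. As $\eps\to0$ such links accumulate only on Reeb links of $\alpha$ in the class $\Gamma$ of action at most $2E$. By \eqref{eq:hatR} and (d), for small $\eps$ all of them satisfy
\[
\int_\Lambda\beta_\eps\leq C\delta\,c_k(\alpha)+b_0\;,\qquad
b_0:=\Big|\int_{\Lambda_0}\zeta\,\rmd t\Big|+C\delta\Act(\Lambda_0)+1\;.
\]
If $C\delta\leq1/2$ and $k$ is large, Lemma \ref{lem:deriv} applies.
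\end{proof}

Since $\eps$ depends on $k$, we need a lower bound that is uniform in $\eps$.

\begin{lem}
\label{lem:lower}
For each $V'<\int_Mm\,\Omega$ there is a finite disjoint union $X$ of balls with $\int_X\omega^2>V'$ that embeds into the negative half-symplectisation of $\alpha'$ for all small $\eps$.
\end{lem}

\begin{proof}
Choose finitely many disjoint flow boxes $B_j=\phi_{[0,t_j]}(D_j)$ over closed transverse discs, and numbers $0<l_j<t_j\min_{B_j}m$, such that $\sum l_j\area(D_j)>V'$. Here area is measured with $\rmd\alpha$. By Fubini's theorem we may assume that $I$ is integrable on each $D_j$.

For a disc $D\subset D_j$ put $e(D)=2\int_{\partial D}(|\alpha|+I)$. Cover most of $D_j$ by finitely many disjoint round discs of radius at most $r$. Shrink each of them by a factor in $(1-\kappa,1)$, chosen so that the boundary integral is at most its mean over these factors. The resulting discs $D$ satisfy $\sum e(D)\area(D)=O(r/\kappa)$. Choosing first $\kappa$ and then $r$ small, we achieve
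\[
\sum_j\sum_{D\subset D_j}\big(l_j-e(D)\big)\area(D)>V'\;.
\]
Discard the discs with $e(D)\geq l_j$. These choices do not depend on $\eps$.

By \eqref{eq:hatR}, for small $\eps$ the Reeb flow of $\alpha'$ embeds the sets $[0,l_j]\times D$ disjointly, and $\alpha'=\rmd t+\alpha'|_D$ on them. The $\rmd\alpha'$-area $a$ of $D$ is at least $(1-o(1))\area(D)$, because $\rho_\eps\geq0$. Since $\int_{\partial D}\alpha'>0$ and $|\alpha'|\leq|\alpha|+I$, there is a function $u\co D\to[0,e(D)]$ such that $\lambda=\alpha'|_D+\rmd u$ is positive along $\partial D$. Put $l=l_j-e(D)$. The region $\{u\leq t\leq u+l\}$ is a copy of $\big([0,l]\times D,\rmd t+\lambda\big)$.

The Liouville vector field of $\lambda$ points out of $D$. Let $\varphi$ be its flow. The map $(r,t,z)\mapsto(r,t,\varphi_{\log r}(z))$, $0<r<1$, pulls $r\,\rmd t+\lambda$ back to $r(\rmd t+\lambda)$. The discs $\varphi_{\log r}(D)$ increase with $r$ and have area $ra$. So for each $n$ the half-symplectisation of the region contains the disjoint symplectic products of the rectangles $(\frac in,\frac{i+1}n)\times(0,l)$ with discs of area $\frac ina$, $0<i<n$. Their total $\omega^2$-volume tends to $la$ as $n\to\infty$. Fix $n$ large, shrink the discs slightly to make their areas independent of $\eps$, and fill most of these products with finitely many balls.
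\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:birkhoff}}]
By (S4) and the two lemmas, $c_k(X)\leq(1+C\delta s_0)c_k(\alpha)+b_0$ for all large $k$. Let $k\to\infty$, and then let $V'$ tend to $\int m\,\Omega$. With (S3) and (c) we obtain
\[
V+s_0(1-C\delta)\leq(1+C\delta s_0)^2\,V\;.
\]
Hence $1\leq C\delta$, which is false for small $\delta$. So no unlinked measure exists, and Lemma \ref{lem:schwartz} applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The return map\label{sec:return}}

\subsection{Setting\label{subsec:setting}}

Let $L_0$ and the closed form $y$ on $N_{L_0}$ be as in Lemma \ref{lem:schwartz}. Let $L\supset L_0$ have at least three components. The fibration pulls back to $N_L$. Its fibre $S$ is a compact connected surface with at least three boundary circles, so $\chi(S)<0$. The return map $f$ is a diffeomorphism of $S$. The form $\rmd\alpha$ is an area form on $\Int S$, and $f^*\alpha-\alpha$ is exact.

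Let $G\cong\pi_1(N_L)$ be the group of pairs consisting of an integer $n$ and a lift of $f^n$ to the universal cover $\wS$. It acts on $\wS$. We write $y(g)=n$, so that the kernel of $y$ is the group of deck transformations.

Throughout Sections \ref{sec:return} and \ref{sec:nt} we fix a closed $1$-form $\eta$ on $M$ that has {\it non-negative integral over every periodic orbit}. Let $\Delta_n(x)$ be the integral of $\eta$ along the orbit from $x\in S$ to its $n$-th return. The {\bf drift} of an $f^n$-invariant probability measure is the integral of $\Delta_n$. Let $\Theta$ be a primitive of $\eta$ on $\wS$. For $y(g)=n$ the number
\begin{equation}
\label{eq:eta}
\eta(g)=\Delta_n(x)+\Theta(x)-\Theta(gx)
\end{equation}
does not depend on $x$, and $\eta\co G\to\R$ is a homomorphism. If $y(g)>0$ and $g$ has a fixed point, then $\eta(g)$ is the integral of $\eta$ over a periodic orbit, so $\eta(g)\geq0$.

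\subsection{Returns of small drift}

\begin{prop}
\label{prop:returns}
Suppose that $x\in\Int\wS$ is not fixed by any $g$ with $y(g)>0$ and $\eta(g)=0$. Then there are $x_i\to x$ and $g_i\in G$ such that
\[
g_ix_i\to x\;,\qquad y(g_i)\to\infty\;,\qquad\limsup\eta(g_i)\leq0\;.
\]
\end{prop}

\begin{proof}
Let $D$ be a small closed disc about $x$, which we also regard as a transverse disc in $M$. Each first return of the flow to $D$ determines an element $g$ with $y(g)>0$ and $gD\cap D\neq\emptyset$. Suppose that $\eta(g)\geq c>0$ for all these $g$.

Thicken $D$ to a flow box $B$, and let $h\geq0$ be a non-zero function supported in its interior. For $s\leq s_0$, with $s_0$ small, the Reeb flow of $\alpha_s=(1+sh)\alpha$ crosses $B$ from bottom to top in bounded time. A periodic orbit of $\alpha_s$ that misses $B$ is an orbit of $R$. One that crosses $B$ exactly $j$ times agrees outside $B$ with $j$ first return segments, so $\eta$ integrates to at least $jc$ over it. Therefore a Reeb link $\Lambda$ of $\alpha_s$ in the class $\Gamma$ crosses $B$ at most $\eta(\Gamma)/c$ times, and $\int_\Lambda\dot\alpha_s$ is bounded independently of $\Lambda$. By Lemma \ref{lem:deriv} the differences $c_k(\alpha_{s_0})-c_k(\alpha)$ are bounded above. This contradicts (S3), because $\alpha_{s_0}$ has larger volume.

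Letting $D$ shrink and $c\to0$ we obtain $x_i$ and $g_i$. If $y(g_i)$ had a bounded subsequence, then some element $g$ would occur infinitely often. It would fix $x$ and satisfy $\eta(g)=0$.
\end{proof}

\subsection{Horseshoes}

\begin{prop}
\label{prop:entropy}
No ergodic measure of a positive power of $f$ has both positive entropy and positive drift.
\end{prop}

\begin{proof}
Suppose there is such a measure. It gives no mass to $\partial S$. Extend $f$ to a closed surface. By Katok's theorem \cite[Theorem S.5.9]{km95} the measure is a weak limit of measures carried by horseshoes, i.e.\ by transitive locally maximal hyperbolic Cantor sets. Periodic measures are dense among the invariant measures of a horseshoe. All but finitely many of its periodic points are accumulated by the horseshoe along all four branches of their invariant manifolds. So there is such a periodic point $p\in\Int S$ with positive drift.

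Near $p$ we therefore find a small rectangle $\RR\cong[-2,2]^2$ with coordinates $(u,v)$ as follows. The point $p$ lies in $Q=(-1,1)^2$. The vertical sides $\partial_v\RR$ lie in $W^s(p)$ and the horizontal sides $\partial_h\RR$ lie in $W^u(p)$. Each of the strips $V_\pm=\{1<\pm u<2\}$ is crossed from bottom to top by a local stable leaf in $W^s(p)$. Each of the strips $H_\pm=\{1\leq\pm v\leq2\}$ is crossed from left to right by a local unstable leaf in $W^u(p)$ that avoids its horizontal sides.

Lift $\RR$ and $p$ to $\wS$. By the inclination lemma, for each of the four pairs $(V,H)$ of such strips there are $b\in G$ with $y(b)>0$ and a rectangle $Z\subset V$ with the following properties. The horizontal sides of $Z$ lie on $\{v=-2\}$ and $\{v=2\}$, we have $bZ\subset H$, and $b$ maps the two vertical sides of $Z$ into opposite vertical sides of $\RR$.

{\it Claim. The numbers $\eta(g)$ with $y(g)>0$ and $gQ\cap Q\neq\emptyset$ are bounded below.}

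Points of $\partial_v\RR$ converge exponentially to the orbit of $p$ in forward time, and points of $\partial_h\RR$ do so in backward time. So $\Delta_n$ is uniformly bounded below on orbit segments that start on $\partial_v\RR$ or end on $\partial_h\RR$. If $\eta(g)$ is very negative, \eqref{eq:eta} therefore gives
\begin{equation}
\label{eq:block}
g(\partial_v\RR)\cap\RR=\emptyset\;,\qquad g(\RR)\cap\partial_h\RR=\emptyset\;.
\end{equation}
The connected set $K=g^{-1}\big([-1,1]\times[-2,2]\big)$ meets $Q$. By \eqref{eq:block} it misses $\partial_v\RR$ and is not contained in $\RR$. If both $H_+$ and $H_-$ contained a path from left to right avoiding $K$, these paths and two arcs of $\partial_v\RR$ would form a loop that separates $K$. So in one of these strips, say $H$, every path from left to right meets $K$.

Define $F\co H\to\R/4\Z$ by $F(x)=u(gx)$ if $gx\in\RR$, and by $F(x)=2$ otherwise. By \eqref{eq:block} this map is continuous and equals $2$ on the vertical sides. Lift it to $\tilde F\co H\to\R$ with $\tilde F=2$ on the left side. Every path from left to right meets one of the disjoint closed sets $\{\tilde F\leq1\}$ and $\{\tilde F\geq3\}$. Since $H$ is a disc, one of them meets every such path. Assume that it is the first; the other case is symmetric, with $V_-$ in place of $V_+$.

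Put $F_1=\min(\tilde F,2)$ on the component of $\{\tilde F>1\}$ that contains the left side, and $F_1=1$ elsewhere. Then $F_1\co H\to[1,2]$ is continuous, equals $2$ on the left side and equals $1$ on the right side. If $1<F_1(x)<2$, then $gx\in\RR$ and $u(gx)=F_1(x)$. Extend $v\circ g$ from $H\cap g^{-1}\RR$ to a continuous map $F_2\co H\to[-2,2]$.

Let $b$ and $Z$ belong to $(V_+,H)$. The function $F_1\circ b-u$ has opposite signs on the vertical sides of $Z$. The function $F_2\circ b-v$ is non-negative on the bottom and non-positive on the top. By the Poincar\'e--Miranda theorem they have a common zero, which is a fixed point of $gb$. Hence $\eta(g)\geq-\eta(b)$. As there are only four elements $b$, the claim follows.

Let $a$ generate the stabiliser of $p$, with $y(a)>0$, so that $\eta(a)>0$. Apply Proposition \ref{prop:returns} at $p$. For fixed $n$ and large $i$ the element $g_ia^{-n}$ has $y>0$ and maps $a^nx_i\in Q$ into $Q$. By the claim, $\eta(g_i)-n\eta(a)$ is bounded below by a constant independent of $n$. For large $n$ this contradicts $\limsup\eta(g_i)\leq0$.
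\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The Nielsen--Thurston decomposition\label{sec:nt}}

By the Nielsen--Thurston classification \cite{flp}, $f$ is isotopic to a homeomorphism $\Phi$ of the following kind. Removing finitely many disjoint essential annuli cuts $S$ into {\bf pieces} of negative Euler characteristic. A power $\Phi^n$ preserves each annulus, each piece and each of their boundary circles. On each piece it is the identity or pseudo-Anosov. The isotopy determines a second action of $G$ on $\wS$, by lifts of powers of $\Phi$, which we write as $g*z$. Formula \eqref{eq:eta} for this action defines the drift for $\Phi$.

\subsection{Pseudo-Anosov pieces}

\begin{prop}
\label{prop:pA}
Let $P$ be a pseudo-Anosov piece and $\wP$ a component of its preimage in $\wS$.
\begin{itemize}
\item[(i)] If $y(g)$ is a positive multiple of $n$ and $g*z=z$ for a regular interior point $z$ of $\wP$, then $g$ has a fixed point in $\Int\wS$.
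\item[(ii)] $\eta$ vanishes on the $*$-stabiliser of $\wP$.
\end{itemize}
\end{prop}

\begin{proof}
Minimising the transverse measures of the two invariant foliations of $P$ over paths, with no contribution outside $P$, gives continuous deck-invariant pseudo-metrics $d^u,d^s$ on $\wS$. Lifts of $\Phi^n$ multiply them by $\lambda>1$ and $\lambda^{-1}$, respectively. Put $d=d^u+d^s$. Boundary lines have $d$-diameter zero. If $z$ lies over a fixed compact set of regular interior points of $P$ and $d(z,z')$ is small, then $z'$ is close to $z$. For these facts see \cite{flp,han85}.

(i) By the scaling property, any $*$-fixed point of $g$ and any boundary line preserved by $g$ has $d$-distance zero from $z$. So $z$ is the only $*$-fixed point, and no boundary line is preserved. The index of $z$ is $\pm1$. Thus the Nielsen class of $g$ is essential and persists under the isotopy \cite{jia83}.

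(ii) Suppose not. We first find a regular periodic point of positive drift. By (i) it suffices to find one of non-zero drift. Take any regular periodic point $z_0\in\wP$, with $a*z_0=z_0$ and $y(a)$ a positive multiple of $n$. If $\eta(a)=0$, then $\eta$ is non-zero on the deck stabiliser $\pi_1(P)$ of $\wP$. The leaves $W^s,W^u$ through $z_0$ project to dense leaves, so their $\pi_1(P)$-translates have connected union. Hence $\pi_1(P)$ is generated by elements $g$ with $gW^u\cap W^s\neq\emptyset$, and one of these has $\eta(g)\neq0$. By the Smale--Birkhoff theorem $a^jg$ has a regular $*$-fixed point for large even $j$, as desired.

A regular periodic point has transverse homoclinic points. So there is a horseshoe $K$ for $\Phi^n$ in the regular interior of $P$ whose orbits spend most of their time near the periodic orbit just found. All invariant measures on $K$ have positive drift. We transfer $K$ to $f$ by Handel's shadowing argument \cite{han85}.

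Call $(x,z)$ a pair if $z$ lies over $K$, and $g*z=z$ and $gx=x$ for some $g$ with $y(g)$ a positive multiple of $n$. By (i) every lift of a periodic point of $K$ occurs in a pair. Fix $c\in G$ with $y(c)=n$. The distance between $cx$ and $c*x$ is bounded on $\wS$, so there is a constant $C_0$ with
\[
d^u(cx,c*z)\geq\lambda\,d^u(x,z)-C_0\;.
\]
For a pair, the sequence $d^u(c^ix,c^i*z)$ is periodic in $i$, hence bounded by $C_0/(\lambda-1)$. Using $c^{-1}$ we bound $d^s$ in the same way.

Now let $(x,z)$ and $(x',z')$ be pairs with $x'$ so close to $x$ that $c^ix'$ is within distance $1$ of $c^ix$ for $|i|\leq j$. Then $d(c^{\pm j}*z,c^{\pm j}*z')$ is uniformly bounded, so $d(z,z')=O(\lambda^{-j})$. Thus $x\mapsto z$ is well defined, uniformly continuous and equivariant. It extends to the closure of its domain and descends to a semi-conjugacy from a compact $f^n$-invariant set $Y\subset S$ onto $K$.

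By compactness the distance between $x$ and $z$ is bounded. By \eqref{eq:eta} the semi-conjugacy therefore preserves drift. Since $K$ has positive entropy, $Y$ carries an ergodic measure of positive entropy and positive drift. This contradicts Proposition \ref{prop:entropy}.
\end{proof}

\subsection{Exact maps of the annulus}

Let $h$ be a homeomorphism of an annulus that is isotopic to the identity, and fix a lift to the universal cover. We quote two results.

\smallskip
{\bf (PB)} (Poincar\'e--Birkhoff theorem, see \cite[Theorem 2.1]{glp}.) The annulus may contain none, one or both of its boundary circles. Suppose that every essential simple loop in the interior meets its image. If two positively recurrent points have rotation numbers $r_1<r_2$, then each reduced fraction $p/q\in(r_1,r_2)$ is the rotation number of a point of period $q$.

\smallskip
{\bf (LT)} (Le Calvez--Tal \cite[Theorem B and Proposition D]{lt22}.) Let the annulus be open, and suppose that no compact invariant subset has positive entropy. Add the two ends to form a sphere. Write $z\leadsto z'$ if for all neighbourhoods $W\ni z$ and $W'\ni z'$ there is $j\geq1$ with $h^j(W)\cap W'\neq\emptyset$. Then periodic points of the annulus on a common $\leadsto$-cycle have the same rotation number. If the two ends lie on a common cycle, then all periodic points have the same rotation number.

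\begin{lem}
\label{lem:annulus}
Let $h$ be a diffeomorphism of an open annulus, isotopic to the identity, such that $h^*\lambda-\lambda$ is exact for a $1$-form $\lambda$ with $\rmd\lambda$ an area form.
\begin{itemize}
\item[(i)] Every essential simple loop meets its image.
\item[(ii)] If no compact invariant set has positive entropy and there are periodic points with three different rotation numbers, then some compact invariant set has non-empty interior.
\end{itemize}
\end{lem}

\begin{proof}
Let $O$ be an open set that contains a neighbourhood of one end and misses a neighbourhood of the other. Then $\int(1_O-1_{h(O)})\,\rmd\lambda=0$. For a smooth half-annulus this is Stokes' theorem, and in general $O$ differs from a half-annulus by a relatively compact set. So if $h(O)\subset O$ or $h^{-1}(O)\subset O$, then $\overline O$ is invariant. This implies (i).

For (ii) denote the ends by $e,e'$. For a neighbourhood $W$ of $e$ put $O^\pm(W)=\bigcup_{j\geq0}h^{\pm j}(W)$. If one of these two sets stays away from $e'$, then its closure is invariant, and it follows that both have the same closure. Hence $e\leadsto e'$ is equivalent to $e'\leadsto e$, and by (LT) neither holds.

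So for small $W$ the set $\overline{O^+(W)}=\overline{O^-(W)}$ is invariant. A point $z$ that lies in all these sets satisfies $e\leadsto z\leadsto e$. By (LT), the periodic points with this property share one rotation number. The same is true at $e'$. A periodic point with a third rotation number thus lies outside $\overline{O^+(W)}\cup\overline{O^+(W')}$ for suitable neighbourhoods $W$ of $e$ and $W'$ of $e'$. The complement of this union is open, invariant and relatively compact.
\end{proof}

\subsection{Absence of twisting}

Give $S$ a hyperbolic metric with geodesic boundary. Adding the limit set to $\wS$ yields a closed disc. Both actions of $G$ extend to this disc, and they agree on the limit set. Let $T\neq1$ be a deck transformation. Remove its two fixed points from the disc and divide by $T$. The result is a closed annulus with interior $A=\Int\wS/T$. An element $t\in G$ that commutes with $T$ induces a homeomorphism of this closed annulus, with lift $t$. We say that $(t,T)$ {\bf twists} if its two boundary rotation numbers differ.

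\begin{prop}
\label{prop:twist}
Let $y(t)>0$ and suppose that $(t,T)$ twists. Then $f$ has a periodic point in $\Int S$, and $\eta(t)=\eta(T)=0$.
\end{prop}

\begin{proof}
The map $h$ induced by $t$ on $A$ is exact for the pull-back of $\alpha$. By Lemma \ref{lem:annulus}(i) and (PB), every rational number $p/q$ in an open interval $J$ is the rotation number of a periodic point in $A$. This gives the first statement. It also shows that $T^{-p}t^q$ has a fixed point, so $\eta(t)-r\eta(T)\geq0$ for $r\in J$.

Suppose that $\eta(t)$ and $\eta(T)$ are not both zero. Then this affine function of $r$ is positive on $J$. Replacing $T$ by $T^{-1}$ if necessary, and $t$ by some $T^{-p}t^q$, we may assume
\[
0\in J\;,\qquad\eta(t)>0\;,\qquad\eta(T)\leq0\;.
\]
We now pass to an annulus in which no rotation number is negative.

Since $t$ has a fixed point, there is an isotopy from the identity to $h$ that fixes a point and whose lift ends at $t$. By \cite{bclr20}, cf.\ \cite[Section 2.1]{lt22}, we may take this isotopy to be maximal. This means that it fixes a non-empty closed set $F\subset A$ pointwise, and that its lift to the universal cover of any component of $A\setminus F$ ends at a map without fixed points.

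Let $z\in A$ be a periodic point with positive rotation number, say of period $q$. Let $U$ be the component of $A\setminus F$ containing $z$, and let $\tilde h$ be the fixed point free lift of $h|_U$. The trajectory of the orbit of $z$ is a loop in $U$ that has some degree $l>0$ in $A$. Let $A'$ be the annular cover of $U$ corresponding to this loop, and let $h'$ be the map induced by $\tilde h$. It is an exact diffeomorphism, and $z$ lifts to a periodic point with rotation number $1/q$.

One end of $A'$ can be compactified by a circle of fixed points with rotation number $0$. If $U$ is not an annulus, it comes from the circle at infinity of a hyperbolic metric on $U$. Otherwise it comes from the prime ends of $U$, using $U\neq A$. See \cite[Sections 2.3 and 2.4]{glp}. By (PB), $h'$ has periodic points in $A'$ with all rational rotation numbers in $(0,1/q)$. Again by (PB), no recurrent point has negative rotation number, because $\tilde h$ has no fixed point.

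A compactly supported ergodic measure of $h'$ thus has rotation number $r\geq0$. By \eqref{eq:eta} its image in $S$ has drift
\begin{equation}
\label{eq:posdrift}
\eta(t)-lr\,\eta(T)\geq\eta(t)>0\;.
\end{equation}
The projection $A'\to S$ is finite-to-one on compact sets, so it preserves the entropy of such measures. By Proposition \ref{prop:entropy} no compact invariant subset of $A'$ has positive entropy. Lemma \ref{lem:annulus}(ii) provides a compact invariant set $K\subset A'$ with non-empty interior.

Since \eqref{eq:posdrift} holds for all ergodic measures on $K$, there are constants $c,c'>0$ with $\Delta_j\geq cj-c'$ on the image of $K$ in $S$, for all $j\geq0$. Apply Proposition \ref{prop:returns} to a point over the interior of this image. We obtain $\eta(g_i)=\Delta_{y(g_i)}(x_i)+o(1)\to\infty$, a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem \ref{thm:main}\label{sec:proof}}

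It suffices to show that the convex cone in $H_1(M;\R)$ generated by the periodic orbits is a linear subspace. Indeed, $-[\gamma]$ is then a non-negative real combination of classes of periodic orbits, hence also a non-negative rational one. Clearing denominators and torsion yields a null-homologous Reeb link containing $\gamma$. A periodic orbit exists by \cite{taub07}.

If the cone is not a subspace, there is a closed $1$-form $\eta$ that is non-negative on all periodic orbits and positive on a simple orbit $\gamma$. Then $b_1(M)>0$, so there are at least three simple periodic orbits by \cite{ch16,chhl1}. Let $\gamma'$ be an arbitrary simple periodic orbit. We apply Sections \ref{sec:return} and \ref{sec:nt} to a set $L\supset L_0\cup\gamma\cup\gamma'$ with at least three components.

Let $\wP$ be a lift of a piece on which $\Phi^n$ is the identity. There is a unique $t\in G$ with $y(t)=n$ whose $*$-action is the identity on $\wP$. It commutes with $\pi_1(P)$ and fixes the limit set of $\wP$ pointwise. Let $T$ generate the deck stabiliser of a boundary line $\ell$ of $\wP$. Then $t$ has rotation number $0$ on the boundary circle of the closed annulus that lies on the side of $\wP$. If $(t,T)$ does not twist, we conclude:
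\begin{itemize}
\item[(1)] If $\ell\subset\partial\wS$, then $t$ has a fixed point on $\ell$.
\item[(2)] If the neighbour $\wP'$ across $\ell$ is also an identity piece, then its element $t'$ equals $t$. Indeed, $t'=T^jt$ for some $j$, and the other rotation number is $-j$.
\end{itemize}

Start with a boundary line $\ell$ of $\wS$ over the torus of $\gamma$, and let $\wP$ be the adjacent lifted piece. The stabiliser of $\ell$ in $G$ is the fundamental group of that torus, on which $\eta$ is non-zero. By Proposition \ref{prop:pA}(ii), $\Phi^n$ is the identity on $P$. The elements $t$ and $T$ generate a subgroup of finite index in the stabiliser, so $(t,T)$ does not twist, by Proposition \ref{prop:twist}. By (1), $t$ represents a periodic orbit on the torus. This orbit covers $\gamma$, and so $\eta(t)>0$.

The element $t$ stabilises each neighbour $\wP'$ of $\wP$. By Proposition \ref{prop:pA}(ii) the neighbour is an identity piece, and by Proposition \ref{prop:twist} and (2) it has the same element $t$. By induction all lifted pieces are identity pieces with this one element $t$. By Proposition \ref{prop:twist} and (1), $t$ has a fixed point on every boundary line of $\wS$. In particular it represents periodic orbits on the tori of both $\gamma$ and $\gamma'$, whence
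\[
\frac{\langle\eta,\gamma'\rangle}{\langle y,\gamma'\rangle}=\frac{\eta(t)}{n}=\frac{\langle\eta,\gamma\rangle}{\langle y,\gamma\rangle}\;.
\]
The right-hand side is positive and independent of $\gamma'$, and $y(R)$ has a positive minimum on $N_{L_0}$. So there is $c>0$ with $\int_{\gamma'}\eta\geq c\,\Act(\gamma')$ for all periodic orbits $\gamma'$. By (S1) we get $\eta(\Gamma)\geq c\,c_k(\alpha)$ for all $k$. This contradicts (S3).
\hfill Q.E.D.

\begin{proof}[{\bf Proof of Corollary \ref{cor:twoinf}}]
There are at least two simple periodic orbits by \cite{ch16}. Suppose that their number is finite and at least three, and let $L$ be their union. Then $f$ has no periodic point in $\Int S$. Propositions \ref{prop:pA}(i) and \ref{prop:twist}, with $\eta=0$, show that there is no pseudo-Anosov piece and that no pair $(t,T)$ twists. By (1) and (2), a single element $t\in G$ has a fixed point on every boundary line of $\wS$. So every periodic orbit has a positive multiple homologous to the image of $t$ in $H_1(M;\Z)$.

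By Theorem \ref{thm:main} this class is torsion. Hence all periodic orbits are torsion classes. By (S1) so is $\Gamma$, and therefore $c_1(\xi)$ is torsion. In that case there are two or infinitely many simple periodic orbits by \cite{chhl2}, a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
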